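\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\xx}{\langle x\rangle}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}

\title[The $\phi^{6}$ kink]
{Asymptotic stability on the whole line\\ for the kink of the 1D $\phi^{6}$ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that every small, smooth and localized perturbation of the
  kink $K=(1+e^{-2x})^{-1/2}$ of the equation
  \begin{equation*}
    \phi_{tt}-\phi_{xx}+\phi-4\phi^{3}+3\phi^{5}=0
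  \end{equation*}
  converges in $L^{\infty}(\mathbb{R})$, at the sharp rate $t^{-1/2}$,
  to a kink in uniform motion. The radiation exhibits modified
  scattering, with different masses on the two sides. The result holds
  for any scalar field model whose linearized operator, a Schr\"odinger
  operator with a steplike potential, has no internal mode and no
  threshold resonance. No symmetry is assumed.
\end{abstract}

\subjclass[2020]{35L71, 35B40, 35C08, 35P25}
\keywords{kinks, asymptotic stability, steplike potentials, modified scattering}
\maketitle

\section{Introduction}\label{sec:intro}

The equation of a real scalar field on the line,
\begin{equation}\label{eq:field}
  \phi_{tt}-\phi_{xx}+U'(\phi)=0,
\end{equation}
has nonconstant equilibria of finite energy as soon as $U$ has two
wells. We assume that $U\ge0$ is smooth and has two consecutive zeros
$\phi_{-}<\phi_{+}$ with
\begin{equation*}
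  U''(\phi_{\pm})=m_{\pm}^{2},\qquad 0<m_{-}\le m_{+}.
\end{equation*}
The \emph{kink} is a solution $K(x)$ of $K'=\sqrt{2U(K)}$ with
$K(\pm\infty)=\phi_{\pm}$; the limits are approached exponentially
fast. It will be convenient to assign the Cauchy data at time $t=1$.
If $\phi$ is a solution, $\sigma=(\ell,y)$, $|\ell|<1$ and
$\gamma=(1-\ell^{2})^{-1/2}$, then
\begin{equation}\label{eq:frame}
  \phi^{\sigma}(t,x)=
  \phi\bigl(1+\gamma(t-1+\ell x),\ y+\gamma(x+\ell(t-1))\bigr)
\end{equation}
is also a solution. In particular $K$ generates the family of
\emph{moving kinks} $K(\gamma(x-y-\ell(t-1)))$.

Orbital stability of the kink is classical \cite{HPW}. The problem of
\emph{asymptotic stability on the whole line} asks whether a
perturbation of $K$ converges uniformly to one moving kink, and what
the remainder looks like. The difficulty is that linear waves decay
only like $t^{-1/2}$, while the equation contains quadratic and cubic
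terms. Already near a constant state these produce logarithmic phase
corrections \cite{De}, \cite{LSo}, \cite{HN}.

Kopylova and Komech \cite{KK} solved the problem for potentials which
are quadratic to a very high order at the wells, so that no long range
effect occurs. For odd perturbations, which keep the kink at rest,
there are the results of Germain and Pusateri \cite{GP} on double
sine-Gordon models, of L\"uhrmann and Schlag \cite{LS} on the
sine-Gordon equation, and the long time estimates of Delort and
Masmoudi \cite{DM} for the $\phi^{4}$ model. Without symmetry, the
sine-Gordon kink was treated by inverse scattering in \cite{CLL} and by
a perturbative method by Chen and L\"uhrmann \cite{CL}. In all these
works $m_{-}=m_{+}$.

The basic example with two different masses is the $\phi^{6}$ model
\cite{Lo},
\begin{equation}\label{eq:phi6}
  U=\tfrac12\phi^{2}(1-\phi^{2})^{2},\qquad
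  K=(1+e^{-2x})^{-1/2},\qquad m_{-}=1,\quad m_{+}=2,
\end{equation}
which describes an interface between two phases not related by a
symmetry. The strongest result we know for it is due to Kowalczyk,
Martel, Mu\~noz and Van Den Bosch \cite{KMMV}, who developed the
virial method of \cite{KMM}. They proved that, for small perturbations
of finite energy, the velocity converges and the solution approaches a
modulated kink on bounded intervals around its center. This gives no
rate of decay, no limit trajectory and no description of the
radiation. To our knowledge the problem on the whole line has remained
open for \eqref{eq:phi6}, and we solve it here.

When $m_{-}<m_{+}$ the linearized operator
\begin{equation*}
  L=-\frac{d^{2}}{dx^{2}}+V(x),\qquad V=U''(K),\qquad
  V(\pm\infty)=m_{\pm}^{2},
\end{equation*}
has a \emph{steplike} potential, and $m_{+}^{2}$ is a threshold
embedded in the continuous spectrum $[m_{-}^{2},\infty)$. Dispersion
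for such operators was first proved by D'Ancona and Selberg \cite{DS},
for the Schr\"odinger flow. Their idea is to treat each half line as a
short range problem with its own momentum
$\rho_{\pm}=(E-m_{\pm}^{2})^{1/2}$. The Jost solutions are regular in
these variables and their Wronskian does not vanish at the embedded
threshold, so that the only singularity left there is the square root.
We use this idea for the linear estimate, and we also build the
nonlinear analysis on it.

The ground state of $L$ is $K'$, with eigenvalue $0$. We assume that
there is no internal mode and no threshold resonance:
\begin{equation}\label{eq:H}
  \text{for $0<E\le m_{-}^{2}$, the only bounded solution of $Lf=Ef$
  is $f=0$.}
\end{equation}
This is true for \eqref{eq:phi6}, see Lemma \ref{lem:crit}. We write
\begin{equation*}
  \tau=\sqrt{t^{2}-x^{2}},\qquad
  \Lambda_{\pm}=\frac{5\,U'''(\phi_{\pm})^{2}}{48\,m_{\pm}^{2}}
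  -\frac{U''''(\phi_{\pm})}{16};
\end{equation*}
for the $\phi^{6}$ model $\Lambda_{-}=3/2$ and $\Lambda_{+}=24$. Our
result is the following.

\begin{theorem}\label{the:main}
  Assume \eqref{eq:H}. There exist $N_{0},\epsilon_{0},C>0$ with the
  following property. If $\phi$ solves \eqref{eq:field} and
  \begin{equation}\label{eq:data}
    \epsilon:=\|\xx^{3}(\phi(1)-K)\|_{H^{N_{0}+1}}
    +\|\xx^{3}\phi_{t}(1)\|_{H^{N_{0}}}\le\epsilon_{0},
  \end{equation}
  then there is $\sigma=(\ell,y)$ with $|\sigma|\le C\epsilon$ such that
  \begin{equation}\label{eq:decay}
    \bigl|\phi(t,x)-K(\gamma(x-y-\ell(t-1)))\bigr|\le C\epsilon\,t^{-1/2},
    \qquad t\ge1,\quad x\in\mathbb{R}.
  \end{equation}
  Moreover there is a continuous function $A:\mathbb{R}\to\mathbb{C}$,
  supported in $[-1,1]$ and bounded by $C\epsilon$, such that for
  $t\ge1$, uniformly in $\pm x\ge0$,
  \begin{equation}\label{eq:asym}
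    \phi^{\sigma}-K=\frac1{\sqrt t}\,\Re\Bigl[A\bigl(\tfrac xt\bigr)
    \exp\Bigl(-im_{\pm}\tau+i\frac{\Lambda_{\pm}\tau}{m_{\pm}t}
    \bigl|A\bigl(\tfrac xt\bigr)\bigr|^{2}\log t\Bigr)\Bigr]
    +O(\epsilon t^{-2/3}).
  \end{equation}
  The function $A$ vanishes identically only if $\phi$ is a moving kink.
\end{theorem}

In Section \ref{sec:lin} we prove local decay for the linearized
equation. In Section \ref{sec:half} we study one side of the kink.
There the radiation solves a nonlinear Klein--Gordon equation with
constant mass, in which the kink and the other side appear only as a
localized source. We use normal forms \cite{Sh}, the boost
$Z=t\partial_{x}+x\partial_{t}$ \cite{Kl} and testing by wave packets
\cite{IT}; as in \cite{LLS}, local decay compensates the growth which
$Z$ produces on localized terms. In Section \ref{sec:kink} the two
sides are put together, in a frame chosen at the final time in the
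manner of \cite{BP}.

The main new step is in Section \ref{sub:in}. A slow wave coming from
the right has energy close to $m_{+}^{2}$ and can leave to the left as
a fast wave. Since the map $\rho_{+}\mapsto\rho_{-}$ has a critical
point at the threshold, the weighted $L^{2}$ norm used in modified
scattering is not preserved, and a direct estimate loses a factor
$t^{1/4}$. We recover this loss, with a gain, by showing that the
nonlinearity sends very little radiation back to the kink. To do so we
test the equation against incoming plane waves with two correctors. One
is a phase, similar to those of long range scattering \cite{IK}, and
the other is quadratic in the solution.

\begin{remark}
  We have made no attempt to optimize the regularity or the weight in
  \eqref{eq:data}. The result of \cite{KMMV} holds in the energy space,
  so it is not contained in ours. The $\phi^{4}$ and sine-Gordon kinks
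  do not satisfy \eqref{eq:H}.
\end{remark}

\section{Resolvent operator and local decay for $L$}\label{sec:lin}

We write $\xx=(1+x^{2})^{1/2}$, $D=-i\partial_{x}$, and $\|\cdot\|_{r}$
for the norm of $L^{r}(\mathbb{R})$. The Fourier transform is unitary.
We first check \eqref{eq:H} by the factorization used in \cite{KMMV}.

\begin{lemma}\label{lem:crit}
  Let $\widetilde V=(U'^{2}/U-U'')(K)$. If $\widetilde V\ge m_{-}^{2}$
  and $\widetilde V\not\equiv m_{-}^{2}$, then \eqref{eq:H} holds. This
  applies to \eqref{eq:phi6}, where $\widetilde V=1+3K^{4}$.
\end{lemma}

\begin{proof}
  With $B=\partial_{x}-K''/K'$ we have $L=B^{*}B$ and
  $BB^{*}=-\partial_{x}^{2}+\widetilde V$. If $f$ is a bounded real
  solution of $Lf=Ef$, then $h=Bf$ is bounded and
  $h''=(\widetilde V-E)h$. For $E\le m_{-}^{2}$ the function $h^{2}$ is
  convex, hence constant. The equation then forces $h=0$, and
  $Ef=B^{*}h=0$. For \eqref{eq:phi6} one has
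  $U'^{2}/U=2(1-3\phi^{2})^{2}$ and $U''=1-12\phi^{2}+15\phi^{4}$.
\end{proof}

Let $P_{c}$ be the orthogonal projection on $\{K'\}^{\perp}$.

\begin{theorem}\label{the:lin}
  Assume \eqref{eq:H}. Then for $j=0,1$ and $t\in\mathbb{R}$
  \begin{equation}\label{eq:lin}
    \|\xx^{-4}e^{it\sqrt L}L^{-j/2}P_{c}h\|_{2}
    \lesssim\jp{t}^{-3/2}\|\xx^{4}h\|_{H^{6}}.
  \end{equation}
\end{theorem}

\begin{proof}
  For $E\ge m_{-}^{2}$ let
  $\rho_{\pm}=(E-m_{\pm}^{2})^{1/2}\in[0,\infty)\cup i[0,\infty)$. The
  Jost solutions of $Lf=Ef$ are
  $f_{\pm}=e^{\pm i\rho_{\pm}x}n_{\pm}(\rho_{\pm},x)$, where
  \begin{equation*}
    n_{+}(\rho,x)=1+\int_{x}^{\infty}
    \frac{e^{2i\rho(y-x)}-1}{2i\rho}\,(V(y)-m_{+}^{2})\,n_{+}(\rho,y)\,dy
  \end{equation*}
  and $n_{-}$ solves the symmetric equation \cite{DT}. The function
  $V-m_{\pm}^{2}$ decays exponentially at $\pm\infty$. Iterating the
  Volterra equation and its derivatives, we find $x_{0}>0$ such that
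  $|n_{\pm}-1|\le1/2$ for $\pm x\ge x_{0}$, while all
  $\rho$-derivatives of $n_{\pm}$ and $\partial_{x}n_{\pm}$ are bounded
  for $\pm x\ge-x_{0}$. Both statements are uniform in $\Im\rho\ge0$.

  The Wronskian $W=f_{+}f_{-}'-f_{+}'f_{-}$ never vanishes. For
  $E>m_{-}^{2}$ this is because $\Im(\bar f_{-}f_{-}')=-\rho_{-}<0$,
  while $\Im(\bar f_{+}f_{+}')=\Re\rho_{+}\ge0$. For $E=m_{-}^{2}$ it
  follows from \eqref{eq:H}. For $E>m_{+}^{2}$ the same two identities
  give $|W|^{2}\ge4\rho_{-}\rho_{+}$. Hence $|W|\gtrsim\sqrt E$.

  The kernel of $(L-E-i0)^{-1}$ is symmetric, and equal to
  $\cK_{E}=f_{+}(x)f_{-}(y)/W$ for $y\le x$. If $x\ge-x_{0}$ and
  $y\le x_{0}$, the above bounds apply to both factors. If
  $x_{0}\le y\le x$, then $f_{-}(y)$ may be exponentially large.
  Following \cite{DS}, we eliminate it by means of
  $(f_{-}/f_{+})'=W/f_{+}^{2}$:
  \begin{equation*}
    \cK_{E}=\frac{f_{-}(x_{0})}{Wf_{+}(x_{0})}f_{+}(x)f_{+}(y)
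    +n_{+}(x)n_{+}(y)\int_{x_{0}}^{y}
    \frac{e^{i\rho_{+}(x+y-2s)}}{n_{+}(s)^{2}}\,ds .
  \end{equation*}
  Here $x+y-2s\ge0$, so the exponential is bounded. The case
  $y\le x\le-x_{0}$ is symmetric. In each case we differentiate with
  respect to $\rho_{\pm}$ and use the chain rule. With
  $d=\min(1,|E-m_{-}^{2}|,|E-m_{+}^{2}|)$ we get
  \begin{equation}\label{eq:ker}
    |\cK_{E}|+d^{1/2}|\partial_{E}\cK_{E}|+d^{3/2}|\partial_{E}^{2}\cK_{E}|
    \lesssim\xx^{3}\jp{y}^{3}.
  \end{equation}
  Moreover $\cK_{E}$ is continuous in $E$, and real at $E=m_{-}^{2}$.

  By Stone's formula and \eqref{eq:H}, the kernel of
  $e^{it\sqrt L}L^{-3-j/2}P_{c}$ is
  \begin{equation*}
    \frac2\pi\int_{m_{-}}^{\infty}e^{it\omega}\,
    \omega^{-5-j}\,\Im\cK_{\omega^{2}}(x,y)\,d\omega .
  \end{equation*}
  For $|t|\ge2$ we integrate by parts once; there are no boundary
  terms. We estimate the region $d\le|t|^{-1}$ directly and integrate
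  by parts again elsewhere. By \eqref{eq:ker} the result is
  $O(|t|^{-3/2}\xx^{3}\jp{y}^{3})$. Applying the operator to $L^{3}h$
  gives \eqref{eq:lin}.
\end{proof}

\section{The equation on a half line}\label{sec:half}

In this section $w$ is a real solution of
\begin{equation}\label{eq:w}
  w_{tt}-w_{xx}+m^{2}w=g(w)+S,\qquad 1\le t\le T_{*},\qquad
  w=S=0\ \text{ for }x\le0,
\end{equation}
where $g(w)=g_{2}w^{2}+g_{3}w^{3}+w^{3}g_{4}(w)$, with $g_{4}$ smooth
and $g_{4}(0)=0$. Let $\omega(\xi)=(m^{2}+\xi^{2})^{1/2}$; we write
$\omega$ also for $\omega(D)$. Set
\begin{equation*}
  \cP=\partial_{t}+i\omega,\qquad v_{0}=w+i\omega^{-1}w_{t},\qquad
  \Sigma=i\omega^{-1}S,
\end{equation*}
so that $w=\Re v_{0}$ and $\cP v_{0}=i\omega^{-1}g(w)+\Sigma$.

We fix $p=40$ and choose the other parameters in the following order.
Only finitely many multilinear operators occur below, and the integer
$k$ is taken larger than the number of derivatives lost in estimating
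them by Lemma \ref{lem:mult}. Then $a>0$ is small, $\delta=a/1000$, the
integer $N$ is large, and finally $\eta>0$ is small. The notation
$t^{\alpha+}$ stands for $t^{\alpha+Ca}$, with $C$ independent of $a$
and $N$. Implicit constants never depend on $\eta$ or $T_{*}$. We also
fix two smooth cutoffs with values in $[0,1]$: $\chi_{0}$ is even, equal
to $1$ on $[-1,1]$ and supported in $[-2,2]$, while $\chi_{1}$ is $0$
on $(-\infty,1]$ and $1$ on $[2,\infty)$.

The local size of the solution is measured by
\begin{equation*}
  \lambda(t)=\|\xx^{-p}v_{0}\|_{H^{2k}}+\|\xx^{p}S\|_{H^{2k}}
  +\|\xx^{p}S_{t}\|_{H^{2k}} .
\end{equation*}
We shall use two sets of bounds, for $1\le t\le T_{*}$:
\begin{equation}\tag{A$_{\eta}$}
\begin{gathered}
  \|v_{0}\|_{H^{N}}+t^{-1}\|xv_{0}\|_{H^{N}}+\|\xx^{p}\Sigma\|_{H^{N}}
  \le\eta t^{\delta},\qquad \|\xx^{2}v_{0}(1)\|_{H^{N}}\le\eta,\\
  \lambda(t)\le\eta t^{a-1},\qquad
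  \int_{1}^{t}s^{2}\lambda(s)^{2}ds\le\eta^{2}t^{2a};
\end{gathered}
\end{equation}
\begin{equation}\tag{B$_{\eta}$}
  \|v_{0}\|_{W^{k,\infty}}\le\eta t^{-1/2},\qquad
  \|Zv_{0}\|_{2}\le\eta t^{a}.
\end{equation}
Notice that (A$_{\eta}$) implies
$\int_{t}^{T_{*}}\lambda\lesssim\eta t^{a-1/2}$.

\begin{theorem}\label{the:half}
  Assume \textup{(A$_{\eta}$)} and \textup{(B$_{\eta}$)}.
  \renewcommand{\labelenumi}{\textit{(\roman{enumi})}}
  \begin{enumerate}
    \item If \textup{(A$_{\eta'}$)} holds with
    $\eta^{2}\le\eta'\le\eta$, then \textup{(B$_{C\eta'}$)} holds.
    \item If $T_{*}=\infty$, then $w$ has the expansion on the right of
    \eqref{eq:asym}, with $\eta$ for $\epsilon$, with mass $m$, with
    $\Lambda=\frac38g_{3}+\frac5{12}g_{2}^{2}m^{-2}$, and with $A$
    supported in $[0,1]$. If $A\equiv0$ then $\|v_{0}\|_{H^{1}}\to0$.
    \item Let $w_{1}$ solve
    $(\partial_{t}^{2}-\partial_{x}^{2}+m^{2})w_{1}=g(w)$ with the same
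    Cauchy data as $w$, and let $w^{o}(t,x)=w_{1}(t,x)-w_{1}(t,-x)$.
    Then for $2\le T\le T_{*}$
    \begin{equation}\label{eq:odd}
      \|\xx^{-p}(w^{o},w^{o}_{t})\|_{L^{2}([T/2,T];H^{7})}
      \lesssim\eta\,T^{0.97a-1}.
    \end{equation}
  \end{enumerate}
\end{theorem}

The exponent in \eqref{eq:odd} is strictly better than the one assumed
for $\lambda$. This gain is what closes the argument in Section
\ref{sec:kink}.

\subsection{Normal form}\label{sub:nf}

The multilinear operator $M$ with symbol $\mu$ is defined by
$M(e^{ix\xi_{1}},\dots,e^{ix\xi_{n}})
=\mu(\xi_{1},\dots,\xi_{n})e^{ix(\xi_{1}+\dots+\xi_{n})}$.
We call $M$ and $\mu$ \emph{tame} if each derivative of $\mu$ is bounded
by a power of the second largest among
$\jp{\xi_{1}},\dots,\jp{\xi_{n}}$. Compositions of tame operators are
tame. From
\begin{equation*}
  (\omega(\xi_{1})+\omega(\xi_{2}))^{2}-\omega(\xi_{1}+\xi_{2})^{2}
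  \ge m^{2}\omega(\xi_{1})/\omega(\xi_{2})
\end{equation*}
and the symmetric inequality we get
\begin{equation*}
  \omega(\xi_{1})+\omega(\xi_{2})-\omega(\xi_{1}+\xi_{2})
  \gtrsim\min(\jp{\xi_{1}},\jp{\xi_{2}})^{-1}.
\end{equation*}
By subadditivity, the same lower bound holds for
$\sum_{1}^{3}\omega(\xi_{j})-\omega(\sum_{1}^{3}\xi_{j})$. It follows
that the reciprocal of $\omega(\sum\xi_{j})-\sum\pm\omega(\xi_{j})$ is
tame for $n=2$ and all signs, and for $n=3$ unless exactly two signs are
$+$.

We can therefore remove, in the usual way, the quadratic terms and then
the nonresonant cubic terms. We obtain $v=v_{0}+B_{2}+B_{3}$, where
$B_{n}$ is a sum of tame $n$-linear expressions in $v_{0},\bar v_{0}$,
such that
\begin{equation}\label{eq:v}
  \cP v=i\cC(v,\bar v,v)+\Sigma+R,\qquad R=R_{4}+R_{S}.
\end{equation}
Here $R_{4}$ is a finite sum of tame expressions of degree at least
four in $v_{0},\bar v_{0},g_{4}(w)$. The term $R_{S}$ is obtained from
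$B_{2}+B_{3}$ by replacing one entry at a time with $\Sigma$ or
$\bar\Sigma$. The symbol $c$ of $\cC$ is tame, and we take it symmetric
in $\xi_{1},\xi_{3}$. It is real, because the quadratic and cubic
symbols in $\cP v_{0}$ are imaginary and those of $B_{2}$ are real.

To find the diagonal value of $c$, insert in \eqref{eq:w}, with $S=0$,
a periodic wave $\alpha\cos\vartheta+O(\alpha^{2})$,
$\vartheta=x\xi-t\Omega$. The second order term is
$\alpha^{2}g_{2}m^{-2}(\frac12-\frac16\cos2\vartheta)$, and at the third
order one finds
$\Omega^{2}=\omega(\xi)^{2}-2\Lambda\alpha^{2}+\dots$. Hence
\begin{equation}\label{eq:diag}
  c_{0}(\xi):=c(\xi,-\xi,\xi)=\Lambda/\omega(\xi).
\end{equation}

Lemma \ref{lem:mult} and interpolation with $H^{N}$ give
\begin{equation}\label{eq:vv0}
\begin{gathered}
  \|v-v_{0}\|_{W^{k,\infty}}\lesssim\eta^{2}t^{-1+},\qquad
  \|R\|_{H^{1}}\lesssim\eta^{2}t^{-3/2+},\\
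  \|v-v_{0}\|_{H^{N}}+\|Z(v-v_{0})\|_{2}\lesssim\eta^{2}t^{-1/2+}.
\end{gathered}
\end{equation}
They also give $\|xv\|_{H^{N}}\lesssim\eta t^{1+\delta}$ and
$\|\xx^{-p}v\|_{H^{k}}\lesssim\lambda$.

Let $z=Zv$ and $J=x-t\omega'(D)=e^{-it\omega}xe^{it\omega}$. We have
\begin{equation}\label{eq:comm}
  \cP Z=(Z+\omega'(D))\cP,\qquad Z=-iJ\omega+x\cP .
\end{equation}
Since $\|x\cP v\|_{2}\lesssim\eta t^{\delta}$, the second identity gives
$\|Jv\|_{2}\lesssim\eta t^{a}$. The functions $z$, $Zv_{0}$, $Jv$ are
$O(\eta t^{1+\delta})$ in $H^{N-1}$, so by interpolation
\begin{equation}\label{eq:zk}
  \|z\|_{H^{k}}+\|Zv_{0}\|_{H^{k}}+\|Jv\|_{H^{k}}\lesssim\eta t^{a+\delta}.
\end{equation}

If $M_{j}$ has symbol $i\partial_{\xi_{j}}\mu$, then
\begin{equation*}
  ZM(f_{1},\dots,f_{n})=\sum_{j}M(\dots,Zf_{j},\dots)
  +\sum_{j}M_{j}(\dots,\partial_{t}f_{j},\dots).
\end{equation*}
We apply this rule to \eqref{eq:v}, and substitute
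$\partial_{t}v=-i\omega v+\cP v$ in the cubic term. The result is
\begin{equation}\label{eq:z}
  \cP z=i\cL z+\cC_{1}(v,\bar v,v)+F_{4}+F_{S}+G,
\end{equation}
where $\cC_{1}$ has a symbol of polynomial growth and
\begin{equation*}
  \cL z=2\cC(z,\bar v,v)+\cC(v,\bar z,v),\qquad
  G=-t\omega'(D)S+x\Sigma_{t}+\omega'(D)\Sigma .
\end{equation*}
The term $F_{S}$ collects the nonlinear expressions containing $\Sigma$.
The term $F_{4}$ collects the others; they have degree at least four,
and at most one entry carries $Z$. In $F_{S}$ we move the weight
$\xx^{p}$ from $\Sigma$ to another entry when $Z$ falls on $\Sigma$. By
\eqref{eq:rep} and \eqref{eq:zk},
\begin{equation}\label{eq:F}
\begin{gathered}
  \|F_{4}\|_{1}\lesssim\eta^{2}t^{-1+a+2\delta},\qquad
  \|F_{4}\|_{2}\lesssim\eta^{2}t^{-3/2+},\\
  \|F_{S}\|_{1}+\|F_{S}\|_{2}\lesssim\eta t^{0+}\lambda .
\end{gathered}
\end{equation}

\subsection{Uniform decay}\label{sub:decay}

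For $|x|<t$ let $\zeta_{0}=mx/\tau$, so that $\omega'(\zeta_{0})=x/t$.
Compactly supported functions of $\zeta_{0}$ are extended by zero to
$|x|\ge t$. We put $\zeta=\zeta_{0}\chi_{0}(\zeta_{0}/4t^{a})$; its
derivatives of order $j$ are $O(t^{-j+})$. The next lemma says that $v$
oscillates with the local frequency $\zeta$, and is small near $x=0$.

\begin{lemma}\label{lem:ray}
  For $j<k$ we have
  \begin{equation}\label{eq:ray}
    \|(D-\zeta)D^{j}v\|_{2}+\|(1-\chi_{0}(\zeta_{0}/t^{a}))D^{j}v\|_{2}
    \lesssim\eta t^{-1+},
  \end{equation}
  \begin{equation}\label{eq:near}
    |D^{j}v|\lesssim\eta t^{-1+}\xx^{1/2},\qquad
    \|v\|_{L^{\infty}(x<0)}+t^{-1/2}\|v\|_{L^{2}(x<0)}\lesssim\eta t^{-1+}.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $A_{1}=\omega'(D)$ and $A_{2}=x/t$. Then $A_{2}-A_{1}=J/t$ and
  $\|[A_{2},e^{isA_{1}}]\|\lesssim|s|/t$. Duhamel's formula gives
  \begin{equation*}
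    \|(e^{isA_{1}}-e^{isA_{2}})h\|_{2}
    \lesssim\jp{s}^{2}t^{-1}(\|Jh\|_{2}+\|h\|_{2}).
  \end{equation*}
  By Fourier inversion, $(\varphi(A_{1})-\varphi(A_{2}))D^{j}v$ is
  $O(\eta t^{-1+})$ in $L^{2}$ whenever $\varphi$ is supported in
  $[-1,1]$ and $\|\varphi\|_{C^{4}}\lesssim t^{0+}$. We take
  $\varphi(\omega'(\xi))$ equal to $\xi\chi_{0}(\xi/4t^{a})$ or to
  $\chi_{0}(\xi/t^{a})$. For large $N$,
  \begin{equation}\label{eq:tail}
    \|(1-\chi_{0}(D/t^{a}))v\|_{H^{k+1}}\lesssim t^{-10}\|v\|_{H^{N}},
  \end{equation}
  and \eqref{eq:ray} follows.

  Next, $|\partial_{x}|h||\le|(D-\zeta)h|$ and
  $|D^{j}v(t,0)|\lesssim\lambda$. Integrating from $0$ we get the first
  bound in \eqref{eq:near}. Finally $w$ and $w_{t}$ vanish for $x<0$,
  and the kernel of $\omega^{-1}$ decays exponentially. Hence $v_{0}$ is
  $O(\lambda)$ in $L^{2}\cap L^{\infty}(x<0)$, and we conclude by
  \eqref{eq:vv0}.
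\end{proof}

In particular
\begin{equation}\label{eq:dens}
  \|\partial_{x}|v|^{2}\|_{2}\lesssim\eta^{2}t^{-3/2+}.
\end{equation}
On functions having a local frequency, multilinear operators act almost
like products.

\begin{lemma}\label{lem:freeze}
  Let $M$, $\mu$ and $r$ be as in \eqref{eq:rep}. Let $\zeta_{j}(x)$ be
  real functions with $\jp{\zeta_{j}}\le B$, and put
  \begin{equation*}
    d_{j}=\sum_{i\le r}\|(D-\zeta_{j})D^{i}f_{j}\|_{2}
    +\|\zeta_{j}'\|_{\infty}\|f_{j}\|_{H^{r}},
  \end{equation*}
  omitting the last term if $\zeta_{j}$ is constant. Then
  \begin{equation*}
    \|M(f_{1},\dots,f_{n})-\mu(\zeta_{1},\dots,\zeta_{n})f_{1}\cdots f_{n}\|_{2}
    \lesssim B^{nr}\sum_{j}d_{j}\prod_{i\ne j}\|f_{i}\|_{W^{r,\infty}}.
  \end{equation*}
  The same holds in $L^{1}$ if one $W^{r,\infty}$ norm in each product
  is replaced by $H^{r}$.
\end{lemma}

\begin{proof}
  Let $h=\jp{D}^{r}f_{j}$. Differentiating $e^{iy\zeta_{j}(x)}h(x-y)$ in
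  $y$, we see that $h(x-y)-e^{-iy\zeta_{j}(x)}h(x)$ is
  $O(\jp{y}^{2}d_{j})$ in $L^{2}_{x}$. Since $r$ is even, replacing one
  $D$ at a time by $\zeta_{j}$ shows that $h-\jp{\zeta_{j}}^{r}f_{j}$ is
  $O(B^{r}d_{j})$ in $L^{2}$. It remains to make these substitutions in
  \eqref{eq:rep}, one factor after another.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:half} (i) and (ii)]
  By Plancherel's theorem in time,
  $\sup_{x}\|\omega'(D)e^{-it\omega}h\|_{L^{2}_{t}}\lesssim\|h\|_{2}$.
  The dual estimate gives
  \begin{equation*}
    \Bigl\|\int_{1}^{t}e^{is\omega}G\,ds\Bigr\|_{2}
    \lesssim\|sS\|_{L^{1}_{x}L^{2}_{s}(1,t)}+\int_{1}^{t}\lambda
    \lesssim\eta't^{a}.
  \end{equation*}
  By \eqref{eq:tame} and \eqref{eq:rep}, the two cubic terms in
  \eqref{eq:z} are $O(\eta^{3}t^{a-1})$ in $L^{2}$. Using also
  \eqref{eq:F}, \eqref{eq:vv0} and \eqref{eq:comm}, we obtain
  \begin{equation}\label{eq:zimp}
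    \|z\|_{2}+\|Zv_{0}\|_{2}+\|Jv\|_{2}\lesssim\eta't^{a}.
  \end{equation}

  Denote by $\Gamma[h](t,\xi)$ the Fourier transform of
  $\chi_{0}(x/\sqrt t)e^{it\omega}h$, and let $\Gamma=\Gamma[v]$. Then
  $|\Gamma[h]|\lesssim t^{1/4}\|h\|_{2}$. More precisely, $\Gamma[h]$ is
  the integral of $h$ against a wave packet which, by integration by
  parts, is $O((1+|x-x_{\xi}|/\sqrt t)^{-3})$, where
  $x_{\xi}=t\omega'(\xi)$.

  Let $j\le k$. By stationary phase, the kernel of
  $D^{j}\chi_{0}(D/t^{a})e^{-it\omega}$ at $x-y$ is $O(t^{-1/2+})$, and
  for $|y|\le2\sqrt t$ it equals
  \begin{equation*}
    (2\pi it\omega''(\zeta_{0}))^{-1/2}\zeta_{0}^{j}\chi_{0}(\zeta_{0}/t^{a})
    e^{-im\tau-iy\zeta_{0}}+O(t^{-3/2+}\jp{y}^{2}),
  \end{equation*}
  with $\zeta_{0},\tau$ evaluated at $(t,x)$. We apply this operator to
  $e^{it\omega}v$ and use \eqref{eq:zimp}, \eqref{eq:tail}:
  \begin{equation}\label{eq:stat}
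    D^{j}v=(it\omega''(\zeta_{0}))^{-1/2}\zeta_{0}^{j}
    \chi_{0}(\zeta_{0}/t^{a})e^{-im\tau}\Gamma(t,\zeta_{0})
    +O(\eta't^{-3/4+}).
  \end{equation}

  Now $\partial_{t}\Gamma=\Gamma[\cP v]+O(t^{-5/4}\|Jv\|_{2})$. By Lemmas
  \ref{lem:ray} and \ref{lem:freeze}, the function
  $\cC(v,\bar v,v)-c_{0}(\zeta)|v|^{2}v$ is $O(\eta^{3}t^{-2+})$ in
  $L^{2}$. By \eqref{eq:dens}, the values of $c_{0}(\zeta)|v|^{2}$ at $x$
  and at $x_{\xi}$ differ by $O(\eta^{2}t^{-3/2+}|x-x_{\xi}|^{1/2})$.
  Thus for $|\xi|\le t^{a}$
  \begin{equation}\label{eq:ode}
    \partial_{t}\Gamma=ic_{0}(\xi)|v(t,x_{\xi})|^{2}\Gamma
    +\jp{\xi}^{-k-2}O(\eta't^{-5/4+}+\lambda).
  \end{equation}
  For $|\xi|\ge t^{a}$ we have instead
  $|\Gamma|\lesssim t^{1/4}\jp{\xi}^{-N}\|v\|_{H^{N}}$. Since $c_{0}$ is
  real, integrating \eqref{eq:ode} from $t=\max(1,|\xi|^{1/a})$ gives
  $|\Gamma|\lesssim\eta'\jp{\xi}^{-k-2}$. As
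  $\omega''=m^{2}\omega^{-3}$, part (i) follows from \eqref{eq:stat} and
  \eqref{eq:vv0}.

  For (ii) take $\eta'=\eta$. By \eqref{eq:stat} we may replace
  $|v(t,x_{\xi})|^{2}$ with $|\Gamma|^{2}/(t\omega''(\xi))$ in
  \eqref{eq:ode}. Integrating, we obtain a continuous function
  $\Gamma_{\infty}$ such that
  \begin{equation*}
    \Gamma=\Gamma_{\infty}
    \exp\bigl(ic_{0}|\Gamma_{\infty}|^{2}\log t/\omega''\bigr)
    +O(\eta t^{-1/4+}),\qquad|\xi|\le t^{a}.
  \end{equation*}
  Taking $t=|\xi|^{1/a}$ we see that
  $|\Gamma_{\infty}|\lesssim\eta\jp{\xi}^{-1/(5a)}$. Hence, for
  $|\zeta_{0}|\ge t^{a}$, both $v$ and the claimed main term are
  $O(\eta t^{-2/3})$. The expansion now follows from \eqref{eq:stat} and
  \eqref{eq:diag}, with
  $A(\omega'(\xi))=(i\omega''(\xi))^{-1/2}\Gamma_{\infty}(\xi)$. By
  \eqref{eq:near}, $A$ vanishes on the negative axis. Finally
  $\|v\|_{H^{1}}\lesssim\|\jp{\xi}\Gamma\|_{2}+\eta t^{-1/2+}$ by
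  \eqref{eq:zk}, and this tends to $0$ if $A\equiv0$.
\end{proof}

\subsection{Incoming waves}\label{sub:in}

Let $n_{0}$ be a large integer, independent of $N$. Consider the
functionals
\begin{equation}\label{eq:psi}
  \Psi[h]=\int\psi(\xi)\widehat h(\xi)\,d\xi,\qquad
  |\psi^{(j)}(\xi)|\le\jp{\xi}^{-n_{0}}\quad\text{for }j\le30 .
\end{equation}
Part (iii) will be deduced from the following estimate.

\begin{lemma}\label{lem:in}
  Let $\cP z_{1}=\cP z-G$, $z_{1}(1)=0$. Then for $2\le T\le T_{*}$
  \begin{equation*}
    \|\Psi[z_{1}]\|_{L^{2}(T/2,T)}\lesssim\eta\,T^{0.96a}.
  \end{equation*}
\end{lemma}

In the proof, constants may grow like a fixed power of $\jp{\xi}$, since
this is absorbed by $\psi$. We also omit powers of $\eta$; every
contribution to $\Psi[z_{1}]$ contains at least one. Write
\begin{equation*}
  (f,h)=\int fh\,dx,\qquad e_{\xi}=e^{i(t\omega(\xi)-x\xi)},\qquad
  \nu=\omega'(\xi),\qquad X=\partial_{t}+\nu\partial_{x}.
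\end{equation*}
Then
\begin{equation}\label{eq:goal}
  \sqrt{2\pi}\,\Psi[z_{1}(s)]=\int\psi(\xi)e^{-is\omega(\xi)}
  \int_{1}^{s}(\cP z-G,e_{\xi})\,dt\,d\xi .
\end{equation}
We shall use the inequality
\begin{equation}\label{eq:basic}
  \Bigl\|\int e^{-is\omega(\xi)}h(\xi)\,d\xi\Bigr\|_{L^{2}_{s}(0,T)}
  \lesssim\min\bigl\{\sqrt{\log T}\,\|\jp{\xi}h\|_{\infty},\
  T^{1/4}\|h\|_{2}\bigr\}.
\end{equation}
To prove it, estimate the region $|\xi|\le T^{-1/2}$ directly, and use
Plancherel's theorem in the variable $\omega$ on the two remaining half
lines.

We introduce the cutoffs
\begin{equation*}
  \chi(t,x)=\chi_{1}(x/t^{0.65})\chi_{0}(\zeta_{0}/t^{a}),\qquad
  \kappa(t,\xi)=1-\chi_{1}(20\,t^{0.4}\nu),
\end{equation*}
and the coefficients
\begin{equation*}
  c_{1}=2c(\xi,-\zeta,\zeta),\qquad c_{2}=c(\zeta,\xi-2\zeta,\zeta).
\end{equation*}
By Lemma \ref{lem:ray},
\begin{equation}\label{eq:inner}
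  \|(1-\chi^{2})|v|^{2}\|_{2}\lesssim t^{-2+}\,t^{0.975}+t^{-3/2+}
  \lesssim t^{-1.025+}.
\end{equation}
On the support of $\kappa\chi$ we have $\nu\le t^{-0.4}/10$ and
$t^{0.65}\le x\le t$. Hence $x/t-\nu\ge x/2t$ and $\zeta-\xi\ge mx/2t$:
the test wave moves transversally to the solution. For $\xi$ in the
support of $\kappa$ we may therefore define
\begin{equation}\label{eq:ab}
  \fa=\frac{\kappa\chi^{2}c_{1}}{x/t-\nu},\quad
  \fb=\frac{\chi}{\zeta-\xi},\qquad
  |\partial_{t}^{i}\partial_{x}^{j}\fa|+|\partial_{t}^{i}\partial_{x}^{j}\fb|
  \lesssim t^{1-i+}x^{-1-j}.
\end{equation}

\subsubsection{First corrector: the term $|v|^{2}z$.}

Let $Q=\kappa\chi^{2}c_{1}|v|^{2}$. Let $\widetilde Q$ be its convolution
in $x$ with $t^{-0.45}\varphi(x/t^{0.45})$, where $\varphi$ is a real
mollifier supported in $[-\frac1{10},\frac1{10}]$. By \eqref{eq:dens} and
\eqref{eq:near} we have $\|Q_{x}\|_{2}\lesssim t^{-3/2+}$, so that
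$\|Q-\widetilde Q\|_{2}\lesssim t^{-1.05+}$. For $t\le T$ define
\begin{equation*}
  \theta(t,x,\xi)=\int_{t}^{T}\widetilde Q(t',x+\nu(t'-t),\xi)\,dt',\qquad
  b=e^{i\theta}.
\end{equation*}
The phase is real and $X\theta=-\widetilde Q$. The integrand vanishes
unless $\nu t'\le t'^{0.6}/10$ and $x+\nu(t'-t)\ge0.9\,t'^{0.65}$. Hence
\begin{equation}\label{eq:supp}
  b=1\qquad\text{for }x\le0.8\,t^{0.65}.
\end{equation}
From the bound on $Q_{x}$ we get, for $j\ge1$,
\begin{equation}\label{eq:thx}
  \|\partial_{x}^{j}\theta\|_{2}\lesssim t^{-1/2+},\qquad
  \|\partial_{x}^{j}\theta\|_{\infty}+\|\theta_{t}\|_{\infty}
  \lesssim t^{-0.725+}.
\end{equation}

Consider now derivatives in $\xi$. The integrand is $O(t'^{-1+})$. Each
derivative costs $t'^{0.4}$ when it falls on $\kappa$, and at most
$t'^{0.55}$ when it falls on $\nu(t'-t)$. For the first derivative we
can use the better bound
$t'\|\widetilde Q_{x}\|_{\infty}\lesssim t'^{-0.725+}$. Moreover, if
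$\nu\ge t^{-0.4}/20$, only the times $t'\le6t$ contribute. We conclude
that
\begin{equation}\label{eq:thxi}
  |\partial_{\xi}b|\lesssim T^{0.4+};\qquad
  |\partial_{\xi}^{j}b|\lesssim t^{0.55j+}\quad
  \text{if $t\ge T/2$ or $\nu\ge t^{-0.4}/20$.}
\end{equation}

The estimate which requires transversality is
\begin{equation}\label{eq:thxx}
  \|\theta_{xx}\|_{2}\lesssim t^{-1.05+}.
\end{equation}
To prove it, we start from the identity
$\partial_{t}|v|^{2}+\partial_{x}M(v,\bar v)=2\Re(\bar v\cP v)$, where
$M$ has symbol $(\xi_{1}-\xi_{2})/(\omega(\xi_{1})+\omega(\xi_{2}))$. We
apply Lemma \ref{lem:freeze} to $M$ and to $\cC$. The main cubic term
drops out because $c_{0}$ is real. Using \eqref{eq:vv0} and
$\|\bar v\Sigma\|_{2}\lesssim\lambda^{2}$, we find
\begin{equation*}
\begin{gathered}
  \partial_{t}|v|^{2}+\partial_{x}(\omega'(\zeta)|v|^{2})
  =\partial_{x}E_{1}+E_{2},\\
  \|E_{1}\|_{2}\lesssim t^{-3/2+},\qquad\|E_{2}\|_{2}\lesssim t^{-2+}.
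\end{gathered}
\end{equation*}
On the support of $\chi$ we have $\omega'(\zeta)=x/t$, and
$Q=(x/t-\nu)\fa|v|^{2}$. Therefore
\begin{equation}\label{eq:Qx}
  Q_{x}=-X(\fa|v|^{2})+\partial_{x}(\fa E_{1})+E_{3}+E_{4},
\end{equation}
with $E_{3}=\fa E_{2}-\fa_{x}E_{1}$ and
$E_{4}=(\fa_{t}+\frac xt\fa_{x})|v|^{2}$. By \eqref{eq:ab},
\eqref{eq:near} and \eqref{eq:dens},
\begin{equation*}
\begin{gathered}
  \|\partial_{x}(\fa|v|^{2})\|_{2}+\|\fa E_{1}\|_{2}\lesssim t^{-1.15+},\\
  \|E_{3}\|_{2}\lesssim t^{-1.65+},\qquad
  \|\partial_{x}E_{4}\|_{2}\lesssim t^{-2.15+}.
\end{gathered}
\end{equation*}
We differentiate \eqref{eq:Qx} in $x$ and mollify. An $x$-derivative on
the mollifier gains $t^{-0.45}$, and a $t$-derivative gains $t^{-1}$.
Thus $\widetilde Q_{xx}=XE_{5}+E_{6}$, with
$\|E_{5}\|_{2}\lesssim t^{-1.15+}$ and
$\|E_{6}\|_{2}\lesssim t^{-2.05+}$. Integration along $X$ gives
\eqref{eq:thxx}.

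Since $\omega''$ is bounded, Taylor's formula for $\omega(D-\xi)$ shows
that $(\partial_{t}-i\omega)((b-1)e_{\xi})-e_{\xi}Xb$ is
$O(\|b_{xx}\|_{2})$ in $L^{2}$. By \eqref{eq:thx} and \eqref{eq:thxx},
\begin{equation}\label{eq:cor1}
  \|(\partial_{t}-i\omega)((b-1)e_{\xi})
  +i\kappa\chi^{2}c_{1}|v|^{2}be_{\xi}\|_{2}\lesssim t^{-1.05+}.
\end{equation}

\subsubsection{Second corrector: the term $v^{2}\bar z$.}

Here we use the factorization
\begin{equation*}
  \omega(\xi_{1}+\xi_{2}-\xi)+\omega(\xi)-\omega(\xi_{1})-\omega(\xi_{2})
  =(\xi_{1}-\xi)(\xi_{2}-\xi)\,\mu_{\xi}(\xi_{1},\xi_{2}),
\end{equation*}
\begin{equation*}
  \mu_{\xi}=\int_{0}^{1}\!\!\int_{0}^{1}
  \omega''\bigl(\xi+s_{1}(\xi_{1}-\xi)+s_{2}(\xi_{2}-\xi)\bigr)\,ds_{1}ds_{2}.
\end{equation*}
The symbol $\mu_{\xi}$ has bounded derivatives, and
$\mu_{\xi}(\zeta,\zeta)\gtrsim(\jp{\xi}+\jp{\zeta})^{-3}$. If $M_{\xi}$
is the corresponding operator, then for any function $Y$
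\begin{equation}\label{eq:null}
  \cP(Y^{2}e_{\xi})=ie_{\xi}M_{\xi}\bigl((D-\xi)Y,(D-\xi)Y\bigr)
  +2e_{\xi}Y\cP Y .
\end{equation}
We choose $Y=\fb v$. By \eqref{eq:near} and \eqref{eq:ab} we have
$|Y|\lesssim t^{0+}x^{-1/2}$, so that
\begin{equation}\label{eq:Y}
  \|Y\|_{\infty}\lesssim t^{-0.325+},\qquad\|Y\|_{2}\lesssim t^{0+}.
\end{equation}
Next, $(D-\xi)Y-\chi v=\fb(D-\zeta)v+vD\fb$ is $O(t^{-0.65+})$ in
$H^{k-1}$. By \eqref{eq:rep}, and Lemma \ref{lem:freeze} applied to
$\chi v$, the first term on the right of \eqref{eq:null} is
$i\mu_{\xi}(\zeta,\zeta)\chi^{2}v^{2}e_{\xi}$ up to $O(t^{-1.15+})$ in
$L^{2}$.

For the second term we need the commutator estimate
\begin{equation}\label{eq:com}
  \|i[\omega,f]h-f_{x}\,\omega'(D)h\|_{2}
  \lesssim\|f_{xx}\|_{\infty}\|h\|_{2}.
\end{equation}
It follows from Taylor's formula for $f$, since $\omega''(D)$ has an
integrable kernel. Using $\omega'(D)v=(xv-Jv)/t$ we get, in $L^{2}$,
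\begin{equation*}
  \cP Y=\fb\,\cP v+\bigl(\fb_{t}+\tfrac xt\fb_{x}\bigr)v-t^{-1}\fb_{x}Jv
  +O(t^{-0.95+}).
\end{equation*}
The second and third terms are $O(t^{-1+})$. On the support of $\chi$ we
have $|\cP v|\lesssim t^{-3/2+}$, while $\|\fb\|_{2}\lesssim t^{0.675+}$.
Hence $\|\cP Y\|_{2}\lesssim t^{-0.825+}$ and
$\|Y\cP Y\|_{2}\lesssim t^{-1.15+}$.

The second corrector is
\begin{equation*}
  \beta=fY^{2},\qquad f=-\kappa\,c_{2}\,b/\mu_{\xi}(\zeta,\zeta).
\end{equation*}
By \eqref{eq:thx}, the derivatives $f_{t},f_{x},f_{xx}$ are
$O(t^{-0.725+})$. We commute $f$ with $\cP$ by \eqref{eq:com}, and use
\eqref{eq:Y}. This gives
\begin{equation}\label{eq:cor2}
  \|\cP(\beta e_{\xi})+i\kappa\chi^{2}c_{2}v^{2}be_{\xi}\|_{2}
  \lesssim t^{-1.05+},\qquad\|\beta\|_{2}\lesssim t^{-0.325+}.
\end{equation}
Notice that $\beta$ is supported in $x\ge t^{0.65}$, and that
$|\partial_{\xi}^{j}\beta|\lesssim t^{0.55j+}$ for $t\ge T/2$.

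\subsubsection{Proof of Lemma \ref{lem:in}.}

Let $\mathcal{B}(t,\xi)=(z,(b-1)e_{\xi})+(\bar z,\beta e_{\xi})$. Then
\begin{equation*}
\begin{split}
  (\cP z-G,e_{\xi})+\partial_{t}\mathcal{B}
  ={}&(\cP z-G,be_{\xi})+\bigl(z,(\partial_{t}-i\omega)((b-1)e_{\xi})\bigr)\\
  &+(\bar z,\cP(\beta e_{\xi}))
  +(G,(b-1)e_{\xi})+(\overline{\cP z},\beta e_{\xi}).
\end{split}
\end{equation*}
The last two terms are $O(t^{-1.325+})$. Indeed $G$ is $O(t^{-10})$ in
$L^{1}(x\ge0.8\,t^{0.65})$, and $\|\cP z-G\|_{2}\lesssim t^{-1+}$.

In the first term we insert \eqref{eq:z}. We apply Lemma
\ref{lem:freeze} in $L^{1}$ to $\cC_{1}$, and in $L^{2}$ to the
transposes of the two operators in $\cL$. The entry $be_{\xi}$ has the
constant local frequency $-\xi$, and for it $d_{j}\lesssim t^{-1/2+}$ by
\eqref{eq:thx}. If $c_{3}$ is the symbol of $\cC_{1}$ at
$(\zeta,-\zeta,\zeta)$, we obtain
\begin{equation*}
\begin{gathered}
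  (i\cL z+\cC_{1}(v,\bar v,v),be_{\xi})=(F_{3},be_{\xi})+O(t^{-3/2+}),\\
  F_{3}=ic_{1}|v|^{2}z+ic_{2}v^{2}\bar z+c_{3}|v|^{2}v .
\end{gathered}
\end{equation*}
We split $F_{3}$ according to
$1=(1-\chi^{2})+\kappa\chi^{2}+(1-\kappa)\chi^{2}$. The first part
contributes $O(t^{-1.025+})$ by \eqref{eq:inner}. In the second part,
the terms containing $z$ and $\bar z$ are cancelled by \eqref{eq:cor1}
and \eqref{eq:cor2}. For the remaining one we use
\begin{equation*}
  D(|v|^{2}ve_{\xi})=(\zeta-\xi)|v|^{2}ve_{\xi}+O(|v|^{2}|(D-\zeta)v|)
\end{equation*}
and integrate by parts in $x$. This gives
\begin{equation*}
\begin{split}
  |(\kappa\chi^{2}c_{3}|v|^{2}v,be_{\xi})|
  &\lesssim t^{0+}\int_{t^{0.65}}^{t}x^{-1/2}|v|^{2}
  \bigl(x^{-1}+|b_{x}|+|(D-\zeta)v|\bigr)dx\\
  &\lesssim t^{-1.325+}.
\end{split}
\end{equation*}
Recalling \eqref{eq:F}, we have proved that
\begin{equation}\label{eq:ident}
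\begin{split}
  (\cP z-G,e_{\xi})={}&-\partial_{t}\mathcal{B}
  +(1-\kappa)(\chi^{2}F_{3},be_{\xi})+(F_{4},be_{\xi})\\
  &+O(t^{-1.025+}+t^{0+}\lambda).
\end{split}
\end{equation}
We insert the four terms in \eqref{eq:goal} and take the norm in
$L^{2}_{s}(T/2,T)$.

The last term is integrable in $t$. By Minkowski's inequality and
\eqref{eq:basic} it contributes $O(\sqrt{\log T})$.

The first term produces $\mathcal{B}(1,\xi)-\mathcal{B}(s,\xi)$. We have
$|\mathcal{B}(1,\xi)|\lesssim\|z(1)\|_{1}\lesssim1$, which again gives
$O(\sqrt{\log T})$. In the contribution of $\mathcal{B}(s,\xi)$ the
oscillating factor is $e^{-ix\xi}$, with $x\ge0.8\,s^{0.65}$ by
\eqref{eq:supp}. By \eqref{eq:thxi}, thirty integrations by parts in
$\xi$ yield the factor $s^{0+}(s^{0.55}/x)^{30}$. So this contribution is
$O(s^{-2})$.

In the second term $\nu\ge t^{-0.4}/20$ and $x\ge t^{0.65}$. The phase
$\vartheta(\xi)=(s-t)\omega(\xi)+x\xi$ satisfies
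\begin{equation*}
  \vartheta'\gtrsim t^{0.65}+st^{-0.4},\qquad
  |\vartheta^{(j)}|\lesssim t^{0.4}\vartheta'\quad(j\ge2).
\end{equation*}
By \eqref{eq:thxi}, thirty integrations by parts yield the factor
$t^{0+}(t^{0.55}/\vartheta')^{30}\lesssim s^{-1}t^{-1.95+}$. After
integration in $x$ and $t$ the contribution is $O(s^{-1})$.

There remains the quartic term. For $t\le T^{0.95}$ we use the $L^{1}$
bound in \eqref{eq:F} and the first bound in \eqref{eq:basic}. We get
\begin{equation*}
  \sqrt{\log T}\;T^{0.95(a+2\delta)}\lesssim T^{0.96a}.
\end{equation*}
For larger $t$, let $I$ be an interval of length $T^{-0.4}$ and fix
$\xi_{0}\in I$. For $\xi\in I$,
\begin{equation*}
  |(F_{4},be_{\xi})|\le|(F_{4}\,b(\xi_{0}),e_{\xi})|
  +\int_{I}|(F_{4}\,\partial_{\xi}b(\xi'),e_{\xi})|\,d\xi' .
\end{equation*}
By Plancherel's theorem and \eqref{eq:thxi}, the norm of the left side
in $L^{2}(I)$ is $O(T^{0+}\|F_{4}\|_{2})$. Its $L^{2}$ norm on a unit
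interval is therefore $O(T^{0.2+}\|F_{4}\|_{2})$. By the second bound in
\eqref{eq:basic}, the contribution is at most a constant times
\begin{equation*}
  T^{0.45+}\int_{T^{0.95}}^{T}t^{-3/2+}dt\lesssim T^{-0.025+}.
\end{equation*}
The lemma is proved. \qed

\subsubsection{Proof of Theorem \ref{the:half} (iii).}

Let $\cP v_{S}=\Sigma$, $v_{S}(1)=0$, and $v_{1}=v_{0}-v_{S}$. Then
$v_{1}=w_{1}+i\omega^{-1}\partial_{t}w_{1}$. By \eqref{eq:comm} we have
$\cP Zv_{S}=G$, so that
\begin{equation*}
  t\partial_{x}v_{1}=z_{1}+e^{-i(t-1)\omega}\bigl(z(1)-x\Sigma(1)\bigr)
  +Z(v_{0}-v)-x\partial_{t}v_{1}.
\end{equation*}
We apply $\Psi$, which is integration against a function of size
$O(\xx^{-30})$, and take the norm in $L^{2}(T/2,T)$.

The first term is estimated by Lemma \ref{lem:in}. The second is a free
wave with $L^{1}$ data, and gives $O(\eta\sqrt{\log T})$ by
\eqref{eq:basic}. For the third, interpolation between $\lambda$ and
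(B$_{\eta}$) gives
$\|\xx^{-20}v_{0}\|_{W^{k,\infty}}\lesssim\eta t^{-3/4+}$. Thus
$\Psi[Z(v_{0}-v)]=O(\eta t^{-3/4+})$ by \eqref{eq:tame}. In the fourth
we write $\partial_{t}v_{1}=(\partial_{t}v_{0}-\Sigma)+i\omega v_{S}$.
The bracket is $O(\eta t^{-1/2})$ in $L^{\infty}$, and $v_{S}$ gives
$O(\eta\sqrt{\log T})$ by \eqref{eq:basic}, because
$\int\|\Sigma\|_{1}dt\lesssim\eta$. In conclusion,
\begin{equation*}
  \|\Psi[\partial_{x}v_{1}]\|_{L^{2}(T/2,T)}\lesssim\eta T^{0.96a-1}.
\end{equation*}

For $x_{0}\in\mathbb{R}$, a fixed multiple of
$\jp{x_{0}}^{-31}\jp{\xi}^{-n_{0}}\xi^{-1}\sin(x_{0}\xi)$ satisfies
\eqref{eq:psi}. With this choice $\Psi[\partial_{x}v_{1}]$ is a multiple
of $\jp{x_{0}}^{-31}\jp{D}^{-n_{0}}v^{o}(t,x_{0})$, where
$v^{o}=w^{o}+i\omega^{-1}w^{o}_{t}$. Integrating in $x_{0}$ we get
\begin{equation*}
  \|\xx^{-p}v^{o}\|_{L^{2}([T/2,T];H^{-n_{0}})}\lesssim\eta T^{0.96a-1}.
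\end{equation*}
On the other hand $\|v^{o}\|_{H^{N}}\lesssim\eta t^{2}$. For large $N$,
interpolation gives \eqref{eq:odd}. \qed

\section{Perturbations of the kink}\label{sec:kink}

We now prove Theorem \ref{the:main}, with $N_{0}=N+1$. Since $U\ge0$,
conservation of energy shows that $\phi$ is defined on the whole plane.
Let $\eta=C_{0}\epsilon$, with $C_{0}$ large. For $|\sigma|\le\eta$,
Lemma \ref{lem:ext} and the exponential decay of $K'$ give
\begin{equation}\label{eq:ext}
  |\partial^{\alpha}(\phi^{\sigma}-K)|\lesssim(\epsilon+|\sigma|)\xx^{-3}
  \qquad\text{for }|x|\ge4|t-1|,\quad|\alpha|\le N+1 .
\end{equation}

\subsection{Modulation}\label{sub:mod}

A subscript $q$ denotes translation, as in $K_{q}=K(x-q)$ and
$L_{q}=-\partial_{x}^{2}+V_{q}$. As long as $\phi^{\sigma}-K$ is small in
$L^{\infty}$, the implicit function theorem gives a unique small $q(t)$,
as regular as $\phi$, such that
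\begin{equation*}
  \phi^{\sigma}=K_{q}+u,\qquad(u,K_{q}')=0 .
\end{equation*}
The equation becomes
\begin{equation}\label{eq:u}
\begin{gathered}
  u_{tt}+L_{q}u=\cN+\ddot qK_{q}'-\dot q^{2}K_{q}'',\\
  \cN=U'(K_{q})+V_{q}u-U'(K_{q}+u).
\end{gathered}
\end{equation}
The two functions $w_{\pm}(t,x)=\chi_{1}(x)u(t,\pm x)$ solve
\eqref{eq:w} with $m=m_{\pm}$ and
$g_{\pm}(w)=m_{\pm}^{2}w-U'(\phi_{\pm}+w)$. The source on the right is
\begin{equation*}
\begin{split}
  S_{+}={}&-2\chi_{1}'u_{x}-\chi_{1}''u+\chi_{1}(m_{+}^{2}-V_{q})u\\
  &+\bigl[\chi_{1}\cN-g_{+}(\chi_{1}u)\bigr]
  +\chi_{1}(\ddot qK_{q}'-\dot q^{2}K_{q}''),
\end{split}
\end{equation*}
and $S_{-}$ is similar. Each term has coefficients which decay
exponentially in $x$. Put
\begin{equation*}
  \lambda_{0}(t)=\|\xx^{-p}(u,u_{t})\|_{H^{2k+1}},\qquad
  \mathcal{E}(t)=\|u\|_{H^{N}}+\|u_{t}\|_{H^{N-1}} .
\end{equation*}
We say that $(\sigma,T_{*})$ is \emph{admissible} if $|\sigma|\le\eta$,
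the decomposition exists on $[1,T_{*}]$ with $|q|\le\eta$,
\begin{equation}\label{eq:final}
  q(T_{*})=\dot q(T_{*})=0,
\end{equation}
both $w_{\pm}$ satisfy (B$_{\eta}$), and for $1\le t\le T_{*}$
\begin{equation}\label{eq:boot}
  \mathcal{E}(t)\le\eta t^{\delta},\qquad\lambda_{0}(t)\le\eta t^{a-1},\qquad
  \int_{1}^{t}s^{2}\lambda_{0}^{2}\,ds\le\eta^{2}t^{2a}.
\end{equation}
We claim that, for $C_{0}$ large and $\epsilon$ small, an admissible pair
satisfies all these inequalities with $\eta/2$ in place of $\eta$.

We differentiate the orthogonality condition twice and use
$L_{q}K_{q}'=0$:
\begin{equation*}
  \bigl(\|K'\|_{2}^{2}-(u,K_{q}'')\bigr)\ddot q
  =-(\cN,K_{q}')+2\dot q\,(u_{t},K_{q}'')-\dot q^{2}(u,K_{q}''').
\end{equation*}
Thus $|\ddot q|\lesssim\lambda_{0}^{2}+\dot q^{2}$, and one more
differentiation gives the same bound for $q^{(3)}$. Integrating backward
from \eqref{eq:final}, we obtain by a continuity argument
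\begin{equation}\label{eq:q}
  |\dot q|\lesssim\eta^{2}t^{2a-2},\qquad|q|\lesssim\eta^{2}t^{2a-1}.
\end{equation}
On the other hand \eqref{eq:frame} and Lemma \ref{lem:ext} give
$(\dot q(1),q(1))=-\sigma+O(\epsilon+|\sigma|^{2})$. Therefore
\begin{equation}\label{eq:sig}
  |\sigma|\lesssim\epsilon+\eta^{2}.
\end{equation}
For $w_{\pm}$ we now have $\lambda\lesssim\lambda_{0}+\dot q^{2}$ and
$\|\xx^{p}\Sigma\|_{H^{N}}\lesssim\mathcal{E}+\eta^{2}$. Moreover, by
\eqref{eq:ext},
\begin{equation*}
  \|xv_{0}\|_{H^{N}}\lesssim t\,\mathcal{E}+\epsilon+\eta^{2},\qquad
  \|\xx^{2}v_{0}(1)\|_{H^{N}}\lesssim\epsilon+\eta^{2}.
\end{equation*}
Consequently, for $\eta_{1}\le\eta$,
\begin{equation}\label{eq:AtoA}
  \text{\eqref{eq:boot} with $\eta_{1}$ in place of $\eta$ implies
  (A$_{\eta'}$) with $\eta'=C(\eta_{1}+\epsilon+\eta^{2})$.}
\end{equation}
In particular Theorem \ref{the:half} applies to $w_{\pm}$, with $C\eta$
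in place of $\eta$.

\subsection{Local decay}\label{sub:loc}

Let $w^{o}_{\pm}$ be the functions given by Theorem \ref{the:half} (iii),
and let
\begin{equation*}
  u_{1}=u-\sum_{\pm}(\chi_{1}w^{o}_{\pm})(t,\pm x).
\end{equation*}
For $x\ge0$, the function $w^{o}_{\pm}$ has the same Cauchy data as
$w_{\pm}$, and solves the Klein--Gordon equation with mass $m_{\pm}$ and
source $g_{\pm}(w_{\pm})$. Hence the data of $u_{1}$ are supported in
$[-2,2]$, and $F=(\partial_{t}^{2}+L)u_{1}$ is the sum of
\begin{equation*}
  \cN-\sum_{\pm}(\chi_{1}g_{\pm}(w_{\pm}))(t,\pm x)
  +(V-V_{q})u+\ddot qK_{q}'-\dot q^{2}K_{q}''
\end{equation*}
and of linear terms in $w^{o}_{\pm},\partial_{x}w^{o}_{\pm}$ with
exponentially decaying coefficients. The displayed expression is also
exponentially localized, and its size is
$O(\lambda_{0}^{2}+|q|\lambda_{0}+\dot q^{2})$. By \eqref{eq:odd},
\eqref{eq:boot} and \eqref{eq:q},
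\begin{equation*}
  \|\xx^{4}F\|_{L^{2}([T/2,T];H^{6})}\lesssim\eta T^{0.97a-1},
  \qquad2\le T\le T_{*}.
\end{equation*}
This bound implies integrability in time, and is preserved by
convolution with $\jp{t}^{-3/2}$. By Theorem \ref{the:lin} and Duhamel's
formula it holds for $\xx^{-4}P_{c}(u_{1},\partial_{t}u_{1})$ in
$L^{2}_{t,x}$. By orthogonality, the components of $u$ and $u_{t}$ along
$K'$ are $O((|q|+|\dot q|)\lambda_{0})$. Using \eqref{eq:odd} once more,
we get
\begin{equation*}
  \|\xx^{-p}(u,u_{t})\|_{L^{2}([T/2,T]\times\mathbb{R})}
  \lesssim\eta T^{0.97a-1}.
\end{equation*}
Interpolating with $\mathcal{E}$, we obtain the bound $\eta T^{0.98a-1}$
in $L^{2}_{t}H^{2k+3}$. By \eqref{eq:u} this also controls
$\xx^{-p}u_{tt}$ in $L^{2}_{t}H^{2k+1}$. Sobolev embedding in time now
gives
\begin{equation}\label{eq:gain}
  \lambda_{0}(t)\lesssim\eta t^{0.98a-1},\qquad
  \int_{1}^{t}s^{2}\lambda_{0}^{2}\,ds\lesssim\eta^{2}t^{1.96a}.
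\end{equation}

Fix a small $\varepsilon_{1}>0$. By \eqref{eq:gain}, the last two
inequalities in \eqref{eq:boot} hold with $\varepsilon_{1}\eta$ in place
of $\eta$ for $t\ge T_{0}(\varepsilon_{1})$. For $t\le T_{0}$, Lipschitz
dependence on the data and \eqref{eq:ext}, \eqref{eq:q}, \eqref{eq:sig}
give $\lambda_{0}\le C(T_{0})(\epsilon+\eta^{2})$. So they hold for all
$t$, provided $C_{0}$ is large and then $\epsilon$ is small, depending on
$\varepsilon_{1}$.

\subsection{High derivatives}\label{sub:high}

Since $u$ is orthogonal to the kernel of $L_{q}$, the quantity
\begin{equation*}
  I=\bigl((1+L_{q})^{N-1}u_{t},u_{t}\bigr)
  +\bigl((1+L_{q})^{N-1}L_{q}u,u\bigr)
\end{equation*}
is comparable to $\mathcal{E}^{2}$. The difference
$\cN-\sum g_{\pm}(w_{\pm})(t,\pm x)$ is $O(\lambda_{0}\mathcal{E})$ in
$H^{N-1}$, and $V_{q}-m_{\pm}^{2}$ decays exponentially for $\pm x\ge0$.
With $\omega_{\pm}^{2}=m_{\pm}^{2}+D^{2}$, equation \eqref{eq:u} gives
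\begin{equation}\label{eq:I}
\begin{split}
  \tfrac12\dot I={}&\sum_{\pm}
  \bigl((1+\omega_{\pm}^{2})^{N-1}\partial_{t}w_{\pm},g_{\pm}(w_{\pm})\bigr)\\
  &+O\bigl((\lambda_{0}+|\dot q|)\mathcal{E}^{2}
  +(\lambda_{0}^{2}+\dot q^{2})\mathcal{E}\bigr).
\end{split}
\end{equation}
The main terms are removed by the normal form. On either side, consider
the Hilbert norm $\|h\|_{*}=\|(1+\omega^{2})^{(N-1)/2}\omega h\|_{2}$. By
the equations for $v_{0}$ and $v$,
\begin{equation*}
\begin{split}
  \tfrac12\tfrac{d}{dt}\bigl(\|v\|_{*}^{2}-\|v_{0}\|_{*}^{2}\bigr)
  ={}&-\bigl((1+\omega^{2})^{N-1}w_{t},g(w)\bigr)\\
  &+\Re\langle v,i\cC(v,\bar v,v)+R\rangle_{*}
  +\Re\langle v-v_{0},\Sigma\rangle_{*}.
\end{split}
\end{equation*}
The first term cancels the corresponding one in \eqref{eq:I}. For the
others, Lemma \ref{lem:mult} gives
\begin{equation*}
\begin{gathered}
  \|i\cC(v,\bar v,v)+R_{4}\|_{H^{N}}\lesssim\eta^{3}t^{\delta-1},\\
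  \|R_{S}\|_{H^{N}}+\|\xx^{-p}(v-v_{0})\|_{H^{N}}
  \lesssim\lambda\,\eta t^{\delta}.
\end{gathered}
\end{equation*}
Hence the derivative of $I+\sum_{\pm}(\|v\|_{*}^{2}-\|v_{0}\|_{*}^{2})$
is $O(\eta^{2}t^{2\delta}(\eta^{2}t^{-1}+\lambda_{0}+|\dot q|))$. The
correction to $I$ is $O(\eta^{3})$ by \eqref{eq:vv0}. Integrating,
\begin{equation*}
  \mathcal{E}(t)\lesssim(\epsilon+\eta^{3/2})\,t^{\delta}.
\end{equation*}

Thus all of \eqref{eq:boot} holds with $\varepsilon_{1}\eta$ in place of
$\eta$. By \eqref{eq:AtoA} and Theorem \ref{the:half} (i), the functions
$w_{\pm}$ satisfy (B$_{\eta''}$) with
$\eta''=C(\varepsilon_{1}\eta+\epsilon+\eta^{2})$. We choose
$\varepsilon_{1}$ small, then $C_{0}$ large, then $\epsilon_{0}$ small.
Together with \eqref{eq:q} and \eqref{eq:sig}, this proves the claim of
Section \ref{sub:mod}.

\subsection{Choice of the frame}\label{sub:frame}

Condition \eqref{eq:final} is equivalent to $\Xi[\phi^{\sigma}](T_{*})
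=\Xi[K]$, where
\begin{equation*}
  \Xi[h](t)=\|K'\|_{2}^{-2}\bigl((h,K'),(h_{t},K')\bigr)\in\mathbb{R}^{2}.
\end{equation*}
We check that this equation is nondegenerate in $\sigma$ at an admissible
pair, however large $T_{*}$ is. From \eqref{eq:frame},
\begin{equation*}
  \partial_{y}\phi^{\sigma}=\gamma(\partial_{x}-\ell\partial_{t})\phi^{\sigma},
  \qquad
  \partial_{\ell}\phi^{\sigma}
  =\gamma^{2}\bigl((T_{*}-1)\partial_{x}+Z_{*}\bigr)\phi^{\sigma},
\end{equation*}
where $Z_{*}=(t-T_{*})\partial_{x}+x\partial_{t}$. At $t=T_{*}$, using
\eqref{eq:final} and $LK'=0$, we find
\begin{equation*}
\begin{gathered}
  \Xi[\partial_{x}\phi^{\sigma}]=(1,0)+O(\eta),\qquad
  \Xi[Z_{*}\phi^{\sigma}]=(0,1)+O(\eta),\\
  \Xi[\partial_{t}\phi^{\sigma}]=O(\lambda_{0}^{2}).
\end{gathered}
\end{equation*}
The Jacobian with respect to $(y,\ell)$ is therefore
$\gamma^{3}(1+O(\eta+T_{*}\lambda_{0}^{2}))$. It is not zero, by
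\eqref{eq:boot}.

For $T_{*}=1$ the same computation, near $\sigma=0$, gives a solution
$\sigma=O(\epsilon)$; it is admissible by \eqref{eq:ext} if $C_{0}$ is
large. By \eqref{eq:ext} and dominated convergence, all the norms in the
definition of admissibility are continuous in $(\sigma,t)$. Hence the
set of $T_{*}$ for which an admissible $\sigma$ exists is closed. By the
claim and the implicit function theorem, it contains a right
neighbourhood of each of its points. So it is $[1,\infty)$.

Let $T_{*}\to\infty$ and take a limit point $\sigma$ of the
corresponding frames. For this $\sigma$, the bounds \eqref{eq:boot},
\eqref{eq:q}, (A$_{C\eta}$) and (B$_{\eta}$) hold for all $t\ge1$. In
particular
\begin{equation}\label{eq:last}
  \phi^{\sigma}-K=w_{\pm}(t,\pm x)+O(\eta t^{-1+})=O(\eta t^{-1/2}),
  \qquad\pm x\ge0 .
\end{equation}
Theorem \ref{the:half} (ii) now gives \eqref{eq:asym}. To obtain
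\eqref{eq:decay}, consider a point with original time coordinate
$t_{0}\ge1$ and new coordinates $(t,x)$. Either $|x|\le4(t-1)$ and
$t\gtrsim t_{0}$, and we use \eqref{eq:last}; or $|x|\ge4|t-1|$ and
$\xx\gtrsim t_{0}$, and we use \eqref{eq:ext}.

Finally, if $A\equiv0$ then $(u,u_{t})\to0$ in $H^{1}\times L^{2}$, so
$\phi^{\sigma}$ has the same energy as $K$. Among the states with limits
$\phi_{\pm}$, the energy is minimized only by the static translates of
$K$. Hence $\phi^{\sigma}=K$. This completes the proof of Theorem
\ref{the:main}.

\appendix
\section{Two lemmas}\label{sec:appendix}

\begin{lemma}\label{lem:mult}
  Let $M$ be an $n$-linear operator whose symbol $\mu$ has polynomially
  bounded derivatives. For a large even integer $r$,
  \begin{equation}\label{eq:rep}
    M(f_{1},\dots,f_{n})(x)=\int\cK(y)\prod_{j}(\jp{D}^{r}f_{j})(x-y_{j})\,dy,
    \qquad\jp{y}^{2p}\cK\in L^{1}(\mathbb{R}^{n}).
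  \end{equation}
  Thus $M$ satisfies H\"older's inequalities, with weights, at the cost
  of $r$ derivatives on each entry. If $M$ is tame and $r$ is large,
  then for $i\ne j$ and $|\alpha|,|\beta|\le p$
  \begin{equation}\label{eq:tame}
    \|\xx^{\alpha+\beta}M(f_{1},\dots,f_{n})\|_{2}\lesssim
    \|\xx^{\alpha}f_{j}\|_{2}\|\xx^{\beta}f_{i}\|_{W^{r,\infty}}
    \prod_{l\ne i,j}\|f_{l}\|_{W^{r,\infty}}.
  \end{equation}
  Moreover $\jp{D}^{N}M=\sum_{j}M^{j}(\dots,\jp{D}^{N}f_{j},\dots)$,
  where the operators $M^{j}$ satisfy \eqref{eq:tame} with $r$
  independent of $N$.
\end{lemma}

\begin{proof}
  For \eqref{eq:rep}, take as $\cK$ a multiple of the inverse Fourier
  transform of $\mu\prod\jp{\xi_{j}}^{-r}$. If $\mu$ is tame, its
  derivatives are bounded by powers of $\max_{l\ne j}\jp{\xi_{l}}$,
  uniformly in $\xi_{j}$. We regard $M$ as a pseudodifferential operator
  acting on $f_{j}$, with symbol $\mathsf{s}(x,\xi_{j})$, and apply
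  \eqref{eq:rep} in the other variables. If $r$ is large, the
  derivatives of $\xx^{\beta}\mathsf{s}$ up to any prescribed order are
  bounded by the product of the $W^{r,\infty}$ norms in
  \eqref{eq:tame}. By the Calder\'on--Vaillancourt theorem \cite{CV}, a
  symbol with sufficiently many bounded derivatives defines a bounded
  operator on $L^{2}$. Commuting with $x$ only differentiates the
  symbol, so the same is true with the weight $\xx^{\alpha}$. This proves
  \eqref{eq:tame}. For the last statement take the symbols
  $\mu\,\jp{\sum\xi_{l}}^{N}/\sum\jp{\xi_{l}}^{N}$; the quotient has
  bounded derivatives.
\end{proof}

\begin{lemma}\label{lem:ext}
  If \eqref{eq:data} holds with $\epsilon_{0}$ small, then
  \begin{equation*}
    |\partial^{\alpha}(\phi-K)|\lesssim\epsilon\xx^{-3}\qquad
    \text{for }|t-1|\le1+|x|/2,\quad|\alpha|\le N_{0}.
  \end{equation*}
\end{lemma}

\begin{proof}
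  Let $h=\phi-K$. Choose a smooth positive $V_{1}$ equal to $V$ for large
  $|x|$, and put
  \begin{equation*}
    \mathsf{e}=\xx^{6}\sum_{|\alpha|\le N_{0}}
    \bigl(|\partial^{\alpha}h_{t}|^{2}+|\partial^{\alpha}h_{x}|^{2}
    +V_{1}|\partial^{\alpha}h|^{2}\bigr).
  \end{equation*}
  For $|s|\le1/2$ let $I(s)$ be the integral of $\mathsf{e}\,dx$ on the
  curve $t-1=s(2+|x|)$. We restrict the curves to the domain of
  dependence of a large interval, so that $I$ is finite and continuous;
  the estimates do not depend on the interval. We have
  $I(0)\lesssim\epsilon^{2}$. By Sobolev embedding on the curve,
  $|\partial^{\alpha}h|\lesssim\xx^{-3}I(s)^{1/2}$ for
  $|\alpha|\le N_{0}$.

  We apply the energy identity for
  $\partial_{t}^{2}-\partial_{x}^{2}+V_{1}$, with the weight $\xx^{6}$,
  to each $\partial^{\alpha}h$. The curves are uniformly spacelike, so
  the flux through them is comparable to $I(s)$. The flux through the
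  null boundary has the good sign. The functions $V-V_{1}$ and $V_{1}'$
  decay exponentially, so, as long as $I\le1$, all interior terms are
  $O(\xx^{-1}\mathsf{e})$. Since $dt=(2+|x|)\,ds$, Gronwall's lemma gives
  $I(s)\lesssim\epsilon^{2}$.
\end{proof}

\end{document}
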